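\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\lrg}{\operatorname{lg}}
\newcommand{\Id}{\mathrm{Id}}
\allowdisplaybreaks[2]

\title[Integer parallelotopes]{\bfseries On integer parallelotopes with nearly optimal surface area}
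\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that \(\R^n\) is tiled by the integer translates of a convex body of surface area at most \(\sqrt n\exp(C\,3^{\log^*n})\), where \(\log^*\) is the iterated logarithm. The isoperimetric inequality forces area of order at least \(\sqrt n\). The best previous construction, due to Naor and Regev, exceeded this order by a factor \(\exp(O(\sqrt{\log n}))\). Our factor grows more slowly than every fixed iterate of the logarithm. The tile is a linear image of a Voronoi cell. We write its area as a sum over bonds, control the bonds of each length by a Brunn--Minkowski inequality, and suppress the short ones with at most \(\log^*n\) sparse codes. Whether the remaining factor can be replaced by a constant is left open.
\end{abstract}

\maketitle

\section{Introduction and main results}
Kelvin's problem for the cubic lattice asks how small the boundary of a body can be if its integer translates tile space. We consider this problem for convex bodies in high dimension.

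A convex body \(K\subset\R^n\) is an \emph{integer parallelotope} if the translates \(K+p\), \(p\in\Z^n\), cover \(\R^n\) and have disjoint interiors. Write \(\area(K)=\vol_{n-1}(\partial K)\) and put
\begin{equation}\label{eq:Sn}
 S(n)=\inf\{\area(K):K\subset\R^n\text{ is an integer parallelotope}\}.
\end{equation}
Every such body has volume one. The isoperimetric inequality and the unit cube therefore give
\[
 \bigl(\sqrt{2\pi e}+o(1)\bigr)\sqrt n\leq S(n)\leq2n.
\]

Interest in the high-dimensional problem comes from its connection with parallel repetition, found by Feige, Kindler and O'Donnell \cite{FKO}. They also improved the bound \(2n\) by a constant factor. Following Raz's counterexample to strong parallel repetition \cite{Raz}, Kindler, O'Donnell, Rao and Wigderson \cite{KORW} constructed tiles of area \(O(\sqrt n)\); see also Alon and Klartag \cite{AlonKlartag}. Those tiles are far from convex. The question whether \(S(n)=O(\sqrt n)\) appears in Braverman and Minzer \cite[Section 6]{BravermanMinzer} and is Question~2 of Naor and Regev \cite{NaorRegev}. The latter authors proved
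\begin{equation}\label{eq:NR}
 S(n)\leq\sqrt n\,e^{C\sqrt{\log n}},
\end{equation}
which is, to our knowledge, the best bound available. Their tile is an orthogonal product of bodies of decreasing dimensions, obtained recursively from sparse parity-check matrices. For the isoperimetric problem for parallelohedra in dimensions three and four, see \cite{HalesSong,NovagaSong}.

The difficulty lies in prescribing the lattice. The Voronoi cell of a dense lattice packing of covolume one contains a ball of radius \(c\sqrt n\), so its area is \(O(\sqrt n)\). A convex tile for \(\Z^n\), in contrast, must be separated by a hyperplane from each of its \(2n\) translates at distance one.

Our starting point is the recent work of Luo and Xie \cite{LuoXie} on the stability of the BCC quantizer. They express the second variation of a Voronoi energy as a sum over bonds, one for each facet. The facet enters with its area divided by the length of the bond, and the divergence theorem supplies an exact sum rule for these weights. We apply the same bond representation to the surface area, in every dimension and for lattices whose facets are not known explicitly.

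The purpose of this paper is to determine \(S(n)\) up to a factor depending only on \(\log^*n\). Here \(\log^*n\) is the number of times the natural logarithm must be applied to \(n\) to reach a value at most one. The letter \(C\) denotes absolute constants.

\begin{theorem}[Nearly optimal integer parallelotopes]\label{thm:main}
For every \(n\geq1\), there is a centrally symmetric integer parallelotope \(K\subset\R^n\), tiling face to face, such that
\begin{equation}\label{eq:main}
 \area(K)\leq\sqrt n\,\exp\bigl(C\,3^{\log^*n}\bigr).
\end{equation}
In particular, \(S(n)=o(\sqrt n\,\log^{(k)}n)\) for every fixed \(k\), where \(\log^{(k)}\) is the \(k\)-fold iterate of the logarithm.
\end{theorem}

Theorem~\ref{thm:main} excludes every lower bound of the form \(\sqrt n\,(\log^{(k)}n)^c\) with \(c>0\). It falls short of the bound \(O(\sqrt n)\) asked for in \cite{BravermanMinzer,NaorRegev}, because the factor in \eqref{eq:main} is unbounded. We do not know whether this factor can be removed.

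The tile is obtained from a Voronoi cell whose area does have the optimal order. The whole loss comes from the linear map that carries its lattice to \(\Z^n\). For a lattice \(\Lambda\subset\R^n\), let
\[
 V_\Lambda=\{x:2x\cdot r\leq|r|^2\text{ for all }r\in\Lambda\}
\]
be its Voronoi cell. All lattices have full rank, and \(\|\cdot\|\) is the Euclidean operator norm.

\begin{theorem}[Round Voronoi cells with short bases]\label{thm:voronoi}
For every \(n\geq1\), there is a nonsingular integer \(n\times n\) matrix \(B\) such that \(\Lambda=B\Z^n\) satisfies
\begin{equation}\label{eq:voronoi}
 \frac{\area(V_\Lambda)}{\vol(V_\Lambda)}\leq C\sqrt n,
 \qquad \|B\|\leq\exp\bigl(C\,3^{\log^*n}\bigr).
\end{equation}
\end{theorem}

We now describe the main steps of the proof. Let \(\RR\) be the set of vectors \(r\in\Lambda\), with both signs, for which \(F_r=V_\Lambda\cap\{2x\cdot r=|r|^2\}\) is a facet. Define the bond weights
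\begin{equation}\label{eq:weights}
 c_r=\frac{\vol_{n-1}(F_r)}{|r|\det\Lambda},\qquad r\in\RR.
\end{equation}
Since \(\vol(V_\Lambda)=\det\Lambda\), we have
\begin{equation}\label{eq:bond}
 \frac{\area(V_\Lambda)}{\vol(V_\Lambda)}=\sum_{r\in\RR}c_r|r|,
 \qquad \sum_{r\in\RR}c_r|r|^2=2n.
\end{equation}
The second identity is the trace of the sum rule used in \cite[Section 2]{LuoXie}. It says that the pyramids over the facets fill the cell.

The sum rule controls bonds of length comparable to \(\sqrt n\). To control shorter bonds, we introduce for \(g>0\) the \emph{core}
\begin{equation}\label{eq:core}
 V_\Lambda(g)=\bigl\{x:|r|^2-2x\cdot r\geq\min\{g,|r|^2/2\}
 \text{ for all }r\in\Lambda\bigr\}.
\end{equation}
A lower bound for its volume gives a truncated sum rule at scale \(g\). We construct lattices \(\Z^n\supset\Lambda_1\supset\dots\supset\Lambda_N\) and scales \(g_1>\dots>g_N\) such that \(V_{\Lambda_\ell}(g_\ell)\) occupies a fraction at least \(e^{-\theta_\ell n}\) of \(V_{\Lambda_\ell}\). The decisive point is that \(\theta_{\ell+1}\) is exponentially small in a power of \(1/\theta_\ell\), until it reaches the order \(n^{-1/2}\). Hence \(N\leq\log^*n\). The successive indices are small, so \(\Lambda_N\) inherits all the truncated sum rules.

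Each step imposes the parity checks of a random code. Averaging over such codes is classical; see Poltyrev \cite{Poltyrev} and Loeliger \cite{Loeliger}. Here the code must also have a sparse basis, and so it must contain words of small weight. We arrange that these words have many large entries, which keeps their bisectors away from the core. A word with few large entries lies in the code with probability at most about the reciprocal of the index.

Section~\ref{sec:geometry} proves the volume inequalities for the core. Section~\ref{sec:codes} constructs the sparse codes. Section~\ref{sec:refinement} carries out one step of the construction. Section~\ref{sec:iteration} iterates this step and proves Theorems~\ref{thm:main} and~\ref{thm:voronoi}. The appendix contains two auxiliary lemmas used for the codes. We make no attempt to optimize constants.

\section{Voronoi geometry and the bond inequality}\label{sec:geometry}
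This section relates the bond weights to the volumes obtained by moving the facets of a Voronoi cell. Its main result is the following truncated form of the sum rule.

\begin{proposition}[Bond inequality]\label{prop:bond}
For every lattice \(\Lambda\) and every \(g>0\),
\begin{equation}\label{eq:bond-inequality}
 \sum_{r\in\RR}c_r\min\{g,|r|^2/2\}
 \leq2\log\frac{\det\Lambda}{\vol V_\Lambda(g)}.
\end{equation}
\end{proposition}

We use the Brunn--Minkowski inequality \cite[Section 7.1]{Schneider} in the form
\begin{equation}\label{eq:BM}
 \vol\bigl((1-t)P+tP'\bigr)\geq(\vol P)^{1-t}(\vol P')^t,
 \qquad 0\leq t\leq1,
\end{equation}
for convex bodies \(P,P'\). Note that \(V_\Lambda(g)\supset\frac12V_\Lambda\), so the core has positive volume.

\begin{proof}
Put \(\mu(r)=\min\{g,|r|^2/2\}\) and
\[
 P_t=\{x:2x\cdot r\leq|r|^2-t\mu(r)\text{ for all }r\in\RR\},
 \qquad 0\leq t\leq1.
\]
Then \(P_0=V_\Lambda\), \(P_1\supset V_\Lambda(g)\), and \(P_t\supset(1-t)P_0+tP_1\). By \eqref{eq:BM},
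\[
 \frac{\vol P_t}{\det\Lambda}\geq
 \left(\frac{\vol V_\Lambda(g)}{\det\Lambda}\right)^t.
\]
The facet \(F_r\) moves inward by \(t\mu(r)/(2|r|)\). Fix a compact subset of the relative interior of each facet. For small \(t\), the inward prisms of these heights over these subsets are disjoint, lie in \(V_\Lambda\), and do not meet the interior of \(P_t\). Exhausting the facets gives
\[
 \frac{\vol P_t}{\det\Lambda}\leq1-\frac t2\sum_{r\in\RR}c_r\mu(r)+o(t).
\]
Comparing the two bounds as \(t\downarrow0\) proves \eqref{eq:bond-inequality}.
\end{proof}

A large core also limits the volume gained by moving the facets outward. To measure this gain, define
\begin{equation}\label{eq:GZ}
 G_\Lambda(x)=\max_{r\in\Lambda}\bigl(2x\cdot r-|r|^2\bigr),
 \qquad
 Z_\Lambda(\lambda)=\frac1{\det\Lambda}\int_{\R^n}e^{-\lambda G_\Lambda(x)}\,dx.
\end{equation}
The function \(G_\Lambda\) is nonnegative and vanishes exactly on \(V_\Lambda\). Thus \(Z_\Lambda\) is decreasing and at least one. For the cubic lattice, \(G_{\Z^n}(x)\geq\sum_i(2|x_i|-1)_+\), and hence
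\begin{equation}\label{eq:Zcube}
 Z_{\Z^n}(\lambda)\leq(1+1/\lambda)^n\leq e^{n/\lambda}.
\end{equation}

\begin{proposition}[Outward growth]\label{prop:outward}
Let \(\Lambda\subset\Z^n\), \(s\geq2\), and \(\theta\geq e^{-s}\). If
\(\vol V_\Lambda(\theta n/s)\geq e^{-\theta n}\det\Lambda\), then
\[
 Z_\Lambda(4s)\leq2e^{4\theta n}.
\]
\end{proposition}

\begin{proof}
Put \(g=\theta n/s\) and \(\nu(r)=\min\{g,\|r\|_1/2\}\). The function \(\nu\) is subadditive. For \(t\geq-1\), let
\[
 P(t)=\{x:2x\cdot r\leq|r|^2+t\nu(r)\text{ for all }r\in\Lambda\}.
\]
Integer vectors satisfy \(\|r\|_1\leq|r|^2\), so \(P(-1)\supset V_\Lambda(g)\). For \(t>0\), we have \(V_\Lambda\supset\frac t{1+t}P(-1)+\frac1{1+t}P(t)\). Therefore \eqref{eq:BM} gives
\begin{equation}\label{eq:Pt}
 \vol P(t)\leq e^{t\theta n}\det\Lambda.
\end{equation}

Let \(y>0\) and \(t=2y/g\), and suppose that \(G_\Lambda(x)\leq y\). Choose \(u\in\Lambda\) maximizing \(2x\cdot u-|u|^2-t\nu(u)\). Comparison with \(0\) gives \(t\nu(u)\leq y\). Thus \(\nu(u)\leq g/2\), that is, \(\|u\|_1\leq g\). Comparison with \(u+r\) gives
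\[
 2(x-u)\cdot r-|r|^2\leq t\bigl(\nu(u+r)-\nu(u)\bigr)\leq t\nu(r)
 \qquad(r\in\Lambda),
\]
so \(x-u\in P(t)\). The number of \(u\in\Z^n\) with \(\|u\|_1\leq g\) is at most
\[
 e^{sg}\sum_{u\in\Z^n}e^{-s\|u\|_1}
 =e^{\theta n}\left(\frac{1+e^{-s}}{1-e^{-s}}\right)^n
 \leq\exp(\theta n+3ne^{-s})\leq e^{4\theta n}.
\]
With \eqref{eq:Pt}, this yields \(\vol\{G_\Lambda\leq y\}\leq e^{4\theta n+2sy}\det\Lambda\). Consequently
\[
 Z_\Lambda(4s)=\frac1{\det\Lambda}\int_0^\infty4se^{-4sy}\vol\{G_\Lambda\leq y\}\,dy
 \leq2e^{4\theta n}.\qedhere
\]
\end{proof}

\section{Sparse codes and nearly universal hashing}\label{sec:codes}
We next construct the random codes. Fix the constants
\begin{equation}\label{eq:constants}
 b=5000,\qquad C_1=16(b+1),\qquad \varepsilon=10^{-6}/C_1,\qquad\gamma=10^{-6}.
\end{equation}
Let \(q\) be an odd prime. An element of \(\F_q\) is \emph{large} if its representative in \((-q/2,q/2)\) has absolute value at least \(q/4\). There are at least \(q/2-1\) large elements. For a vector \(z\) over \(\F_q\), let \(\wt(z)\) be its number of nonzero entries and \(\lrg(z)\) its number of large entries. We call \(z\) \emph{tame} if
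\[
 z\ne0\qquad\text{and}\qquad\lrg(z)\leq\varepsilon\wt(z).
\]
A \emph{sparse code} of codimension \(m\) is a subspace
\begin{equation}\label{eq:sparse}
 \CC=\{z\in\F_q^n:(U^{-1}z)_i=0\text{ for all }i\in I\},\qquad|I|=m,
\end{equation}
where \(U-\Id\) is strictly triangular for some ordering of the coordinates and has at most \(3(b+1)q\) nonzero entries in each row and each column.

\begin{proposition}[Hashing of tame vectors]\label{prop:hash}
There is an absolute constant \(q_0\) with the following property. Let \(q\geq q_0\) be prime, and let \(m,n\) be integers with \(m\geq n^{1/3}\) and \(q\leq(n/m)^\gamma\). Then there is a random sparse code \(\CC\subset\F_q^n\) of codimension \(m\) such that every tame \(z\) satisfies
\begin{equation}\label{eq:hash}
 \Prob(z\in\CC)\leq4n\exp\bigl(me^{-(n/m)^\gamma}\bigr)\,q^{-m}.
\end{equation}
\end{proposition}

The syndrome of \(z\) is computed by passing a state through a sequence of layers. A wide part of the state amplifies \(z\), and a narrow part collects random samples of the amplified signal. Layered expander constructions go back to Sipser and Spielman \cite{SipserSpielman,Spielman}. Amplifying by a code before randomizing is the idea behind the linear-size hash functions of \cite{IKOS,DrukIshai}. Our setting differs in that every wire is itself a coordinate of \(z\), and tameness is needed to prevent cancellation.

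Throughout this section, put
\[
 \rho=\frac nm,\qquad T_0=\lceil\rho^{4\gamma}\rceil,\qquad
 k=\Bigl\lfloor\frac m{1000q}\Bigr\rfloor,\qquad w=\frac{4m\log q}{\log\rho}.
\]
The hypotheses give \(\rho^\gamma\geq q\) and \(m\geq\rho^{1/3}\). We freely use inequalities that hold once \(q_0\) is large enough. In particular, \(k\geq m/(2000q)\) and \(m/T_0\leq\varepsilon w\).

By Lemma~\ref{lem:expander}, there is a bipartite multigraph \(\Gamma\) with left vertex set \(\{0,\dots,b\}\times[m]\) and right vertex set \([m]\) having the following properties. The \(2q\) edges at each left vertex are labeled by \(\F_q\times\{0,1\}\). Each right vertex has degree \(2q(b+1)\). For a set \(X\) of left vertices, call an edge leaving \(X\) \emph{lonely} if no other edge leaving \(X\) has the same right endpoint. Then
\begin{equation}\label{eq:lonely}
 |X|\leq k\quad\Longrightarrow\quad
 \text{at most \(q|X|/10\) edges leaving \(X\) are not lonely.}
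\end{equation}

Divide the \(n\) coordinates into layers \(0,\dots,T\), made of blocks that are copies of \([m]\). Layer \(j\) has a \emph{register} block, numbered \(0\), if \(j\leq T_0\). It has \emph{feeder} blocks, numbered \(1,\dots,b\), if \(j\geq1\). Take the least \(T\) with \((T_0+1)m+Tbm\geq n\), and discard the surplus coordinates from layer \(T\). Then \(2T_0+1<T\leq n\).

For \(0\leq j<T\), we define a random linear map \(A_j\) from layer \(j+1\) to layer \(j\). It is specified by edges with multipliers: each edge adds its multiplier times the entry at its source to the entry at its target. All random choices below are independent.
\begin{enumerate}
\item[(a)] Each feeder block of layer \(j\) is joined by a copy of \(\Gamma\) to the feeder blocks of layer \(j+1\). The register block of layer \(j\), if present, is joined by a copy of \(\Gamma\) to all blocks of layer \(j+1\). Edges at absent left vertices are omitted. An edge labeled \((a,0)\) has multiplier \(a\). An edge labeled \((a,1)\) has a uniformly random multiplier in \(\F_q\).
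\item[(b)] If \(j<T_0\), the edges in (a) between the two register blocks define an \(m\times m\) matrix. We add to it a diagonal matrix with entries in \(\{0,1\}\), depending only on that matrix, so that the sum \(M_j\) is invertible. This is possible by Lemma~\ref{lem:diagonal}.
\item[(c)] If \(j<T_0\), choose a uniformly random permutation \(\tau_j\) of \([m]\). Join coordinate \(i\) of each feeder block of layer \(j+1\) to coordinate \(\tau_j(i)\) of the register block of layer \(j\), with a uniformly random multiplier.
\end{enumerate}
Each row and column of \(A_j\) has at most \(3(b+1)q\) nonzero entries. Every layer \(j<T\) has a block that is joined in (a) to all blocks of layer \(j+1\). We fix one and call it the \emph{full block}.

For \(z=(z_0,\dots,z_T)\in\F_q^n\), define the states
\begin{equation}\label{eq:states}
 \sigma_T=z_T,\qquad\sigma_j=A_j\sigma_{j+1}+z_j,
\end{equation}
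and let \(\CC_0=\{z:\sigma_0=0\}\). Since \(z_j=\sigma_j-A_j\sigma_{j+1}\), this is a sparse code of codimension \(m\). Write \(s_j=\wt(\sigma_j)\), and let \(s_j'\) be the weight of the feeder part of \(\sigma_j\). The feeder parts depend only on \(z\) and on the edges between feeder blocks.

Let \(\LL\) be the union of the layers \(0,\dots,2T_0\), so that \(|\LL|\leq\rho^{5\gamma}m\). We call \(z\) \emph{late} if it has at most \(10^{-5}\max\{\wt(z),w\}\) nonzero entries outside \(\LL\). The first lemma holds for every outcome of the random choices.

\begin{lemma}[Tame vectors create dense states]\label{lem:dense}
Let \(z\) be tame. If \(z\in\CC_0\), then \(s_j>k\) for some \(j\). If \(z\) is not late, then \(s_j'>k\) for some \(j>T_0\).
\end{lemma}

\begin{proof}
Suppose that \(s_{j+1}\leq k\), and let \(X\) be the support of \(\sigma_{j+1}\). Consider the edges from \(X\) to the full block of layer \(j\). At each vertex of \(X\), the edges labeled \((a,0)\) carry all \(q\) multiples of a nonzero element. At least \(q/2-1\) of these values are large. By \eqref{eq:lonely}, at most \(q|X|/10\) edges are not lonely. The edges in (b) and (c) affect at most \(|X|\) further targets. Hence \(A_j\sigma_{j+1}\) has at least \(q|X|/4\) large entries, and
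\[
 \lrg(z_j)\geq\frac q4s_{j+1}-s_j.
\]
In addition, \(\wt(z_j)\leq s_j+3(b+1)q\,s_{j+1}\) for every \(j\), where \(s_{T+1}=0\). If \(s_j\leq k\) for all \(j>t\), summation over \(j\geq t\) gives
\begin{equation}\label{eq:summed}
 \sum_{j>t}s_j\leq\frac5q\bigl(\lrg(z)+s_t\bigr),
 \qquad
 \sum_{j\geq t}\wt(z_j)\leq C_1\bigl(\lrg(z)+s_t\bigr).
\end{equation}

If \(z\in\CC_0\) and all \(s_j\leq k\), take \(t=0\). Then \(\wt(z)\leq C_1\lrg(z)\), which contradicts tameness.

For the second assertion, note that \(s_j'=s_j\) for \(j>T_0\), and suppose that all these weights are at most \(k\). The first inequality in \eqref{eq:summed}, with \(t=T_0+1\), shows that some \(t\in\{T_0+2,\dots,2T_0+1\}\) satisfies
\[
 s_t\leq\frac{\lrg(z)+k}{T_0}\leq\lrg(z)+\frac m{T_0}.
\]
Apply the second inequality in \eqref{eq:summed} with this \(t\). The weight of \(z\) outside \(\LL\) is at most
\[
 2C_1\Bigl(\lrg(z)+\frac m{T_0}\Bigr)
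 \leq2C_1\varepsilon\bigl(\wt(z)+w\bigr)\leq10^{-5}\max\{\wt(z),w\}.
\]
Thus \(z\) is late.
\end{proof}

\begin{lemma}[Dense states persist]\label{lem:persist}
For every \(z\in\F_q^n\),
\begin{align}
 \Prob(s_{j+1}>k\geq s_j)&\leq2^mq^{-m/5000}&&(0\leq j<T),\label{eq:collapse}\\
 \Prob(s_{j+1}'>k\geq s_j')&\leq q^{-m}&&(1\leq j<T).\label{eq:collapse-feeder}
\end{align}
\end{lemma}

\begin{proof}
Among \(M\geq4k\) independent uniform elements of \(\F_q\), the probability that at most \(k\) are nonzero is at most
\begin{equation}\label{eq:few}
 2^Mq^{k-M}\leq q^{-M/2}.
\end{equation}
Condition on \(\sigma_{j+1}\), which is independent of \(A_j\). Let \(X\) consist of \(k\) points of its support, chosen in the feeder blocks when proving \eqref{eq:collapse-feeder}. In each copy of \(\Gamma\) attached to all of \(X\), at least \(0.9qk\geq m/2500\) edges with random multipliers are lonely for \(X\). These edges have distinct targets. Their multipliers make the corresponding entries independent and uniform, apart from the term in (b).

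The feeder blocks receive no term from (b), and together they contain at least \(bm/2500=2m\) such entries. This proves \eqref{eq:collapse-feeder}. For \eqref{eq:collapse}, use the full block. Given \(\sigma_{j+1}\), the term in (b) has at most \(2^m\) possible values. Apply \eqref{eq:few} for each value and sum.
\end{proof}

\begin{lemma}[Equidistribution of the register]\label{lem:register}
For every \(z\in\F_q^n\),
\[
 \Prob\bigl(\sigma_0=0\text{ and }s_j'>k\text{ for }1\leq j\leq T_0\bigr)
 \leq\exp\bigl(me^{-\rho^\gamma}\bigr)q^{-m}.
\]
\end{lemma}

\begin{proof}
Condition on all choices except those in (c). This fixes the feeder states and the matrices \(M_j\), and we may assume that \(s_j'>k\) for \(1\leq j\leq T_0\). Let \(J_j\subset[m]\) be the set of indices at which some feeder block of \(\sigma_{j+1}\) is nonzero. For \(0\leq j<T_0\), we have \(|J_j|\geq\alpha m\), where \(\alpha=k/(bm)\). By \eqref{eq:states},
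\[
 \sigma_0=v+\sum_{j=0}^{T_0-1}M_0\cdots M_{j-1}\xi_j.
\]
Here \(v\) is fixed, the \(\xi_j\) are independent, and, given \(\tau_j\), the vector \(\xi_j\) is uniform among those supported in \(\tau_j(J_j)\).

For \(y\in\F_q^m\), put \(y_j=(M_0\cdots M_{j-1})^Ty\). The expectation of \(e^{2\pi i\,y_j\cdot\xi_j/q}\) is the probability that \(\tau_j(J_j)\) avoids the support of \(y_j\). This is at most \((1-\alpha)^{\wt(y_j)}\). Each map \(y\mapsto y_j\) is a bijection, so Fourier inversion and H\"older's inequality give
\begin{align*}
 q^m\,\Prob(\sigma_0=0)
 &\leq\sum_y\prod_{j=0}^{T_0-1}(1-\alpha)^{\wt(y_j)}
 \leq\sum_y(1-\alpha)^{T_0\wt(y)}\\
 &=\bigl(1+(q-1)(1-\alpha)^{T_0}\bigr)^m
 \leq\exp\bigl(mqe^{-\alpha T_0}\bigr).
\end{align*}
Finally, \(\alpha T_0\geq\rho^{4\gamma}/(2000bq)\geq\rho^{2\gamma}\geq\rho^\gamma+\log q\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hash}]
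Put \(\Theta=\exp(me^{-\rho^\gamma})\). We distinguish three kinds of tame vectors.

First, let \(z\) be tame and not late. By Lemma~\ref{lem:dense}, \(s_j'>k\) for some \(j>T_0\). Either one of the events in \eqref{eq:collapse-feeder} occurs, or \(s_j'>k\) for all \(1\leq j\leq T_0\). Lemmas~\ref{lem:persist} and~\ref{lem:register} give
\begin{equation}\label{eq:not-late}
 \Prob(z\in\CC_0)\leq(T+\Theta)q^{-m}.
\end{equation}

Second, consider the tame late vectors of weight at most \(w\). For \(0<x\leq1\), the space \(\F_q^M\) has at most \(x^{-h}e^{qxM}\) vectors of weight at most \(h\). Use this with \(x=\rho^{-6\gamma}\) inside \(\LL\) and with \(x=\rho^{-2}\) outside \(\LL\). Since \(\rho^w=q^{4m}\), the number of vectors under consideration is at most
\[
 e^{2m}\rho^{(6\gamma+2\cdot10^{-5})w}\leq e^{2m}q^{1.1\cdot10^{-4}m}.
\]
If a tame vector lies in \(\CC_0\), then \(s_0=0\) and some \(s_j>k\), so one of the events in \eqref{eq:collapse} occurs. This has probability at most \(T2^mq^{-2\cdot10^{-4}m}\). Let \(\mathcal G\) be the event that \(\CC_0\) contains no tame late vector of weight at most \(w\). As \(T\leq n\leq m^3\), a union bound gives \(\Prob(\mathcal G)\geq1/2\).

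Third, let \(z\) have weight \(h>w\), and let \(\varphi\) be an independent uniformly random permutation of the \(n\) coordinates. If \(\varphi z\) is late, at least half of its support lies in \(\LL\). Hence
\begin{equation}\label{eq:late}
 \Prob(\varphi z\text{ is late})\leq2^h\Bigl(\frac{|\LL|}n\Bigr)^{h/2}
 \leq\rho^{-h/4}\leq q^{-m}.
\end{equation}

Now let \(\CC=\varphi^{-1}\CC_0\), conditioned on \(\mathcal G\). It is a sparse code of codimension \(m\). Permutations preserve weight and tameness. By \eqref{eq:not-late} and \eqref{eq:late}, every tame \(z\) satisfies
\[
 \Prob(z\in\CC)\leq2(T+\Theta+1)q^{-m}\leq4n\Theta q^{-m}.\qedhere
\]
\end{proof}

\section{Refinement of a lattice}\label{sec:refinement}
We now use a sparse code to pass from a lattice with small outward growth to a sublattice with a much larger core. From here on, \(q_0\) is the constant of Proposition~\ref{prop:hash}, increased if necessary so that \((16/q_0)^2\leq\varepsilon/2\).

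\begin{proposition}[Refinement step]\label{prop:refine}
There is an absolute constant \(\lambda_0\) with the following property. Let \(Q\geq1\) be an integer and \(\Lambda\) a lattice with \(Q\Z^n\subset\Lambda\subset\Z^n\). Suppose that \(\lambda\geq\lambda_0\) and
\begin{equation}\label{eq:refine-hyp}
 2q_0Q\leq\lambda^{\gamma/2},\qquad Z_\Lambda(\lambda)\leq e^{n/\lambda},\qquad
 \max\Bigl\{e^{-\lambda^{\gamma/2}},\frac{100}{\sqrt n}\Bigr\}\leq\theta\leq\frac1\lambda.
\end{equation}
Then there are a prime \(q\in[q_0Q,2q_0Q]\) and a sparse code \(\CC\subset\F_q^n\) such that \(\Lambda'=\{r\in\Lambda:r\bmod q\in\CC\}\) satisfies
\begin{equation}\label{eq:refine}
 \vol V_{\Lambda'}\Bigl(\frac{\theta n}{4\lambda}\Bigr)\geq e^{-\theta n}\det\Lambda',
 \qquad[\Lambda:\Lambda']\leq Z_\Lambda(\lambda)^2e^{\theta n}.
\end{equation}
\end{proposition}

The proof finds a set whose volume is almost \(\det\Lambda'\) and places half of it in the core. This set lies in the cube \([-Q,Q]^n\), where vectors that are not tame impose no constraint.

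\begin{lemma}[Vectors that are not tame]\label{lem:safe}
Let \(q\geq q_0Q\) be prime, and let \(r\in\Z^n\) be such that \(r\bmod q\) is not tame. Then \(|r|^2-2x\cdot r\geq|r|^2/2\) for every \(x\in[-Q,Q]^n\).
\end{lemma}

\begin{proof}
It suffices to show that \(|r|^2\geq4Q\|r\|_1\). Suppose otherwise, and let \(h\geq1\) be the number of nonzero entries of \(r\). By Cauchy--Schwarz, \(|r|^2<16Q^2h\). Hence at most \((16Q/q)^2h\leq\varepsilon h/2\) entries have absolute value at least \(q/4\). The other nonzero entries are nonzero and not large modulo \(q\). Thus \(r\bmod q\) has weight at least \(h/2\) and at most \(\varepsilon h/2\) large entries. It is therefore tame, a contradiction.
\end{proof}

The set is a typical set of a log-concave density. We use the following bound on the information content: if a random vector \(Y\in\R^n\) has a log-concave density \(f\), then
\begin{equation}\label{eq:varentropy}
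 \operatorname{Var}\bigl(\log f(Y)\bigr)\leq n.
\end{equation}
See Fradelizi, Madiman and Wang \cite{FMW} for a proof and for its history. A bound of this order was first obtained by Bobkov and Madiman \cite{BobkovMadiman}.

\begin{lemma}[A typical set]\label{lem:typical}
Under the hypotheses of Proposition~\ref{prop:refine}, put \(g=\theta n/(4\lambda)\). There are a number \(H\) with \(0\leq H\leq2\log Z_\Lambda(\lambda)+\theta n/5\) and a measurable set \(\Omega\subset[-Q,Q]^n\) such that
\begin{equation}\label{eq:typical-volume}
 \vol\Omega\geq\tfrac34e^{H-0.12\theta n}\det\Lambda,
\end{equation}
and every \(x\in\Omega\) satisfies
\begin{equation}\label{eq:competitors}
 \#\{r\in\Lambda:|r|^2-2x\cdot r<g\}\leq e^{H+0.52\theta n}.
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
 \psi(x)=\Bigl(\sum_{r\in\Lambda}e^{2\lambda(2x\cdot r-|r|^2)}\Bigr)^{-1}
 =\frac{e^{-2\lambda|x|^2}}{\sum_{r\in\Lambda}e^{-2\lambda|x-r|^2}}.
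\]
The first expression shows that \(\psi\) is log-concave and that \(\psi\leq e^{-2\lambda G_\Lambda}\leq1\). The second shows that \(\sum_{r\in\Lambda}\psi(x+r)=1\), so \(\int\psi=\det\Lambda\).

We first estimate \(p=(\det\Lambda)^{-1}\int_{[-Q,Q]^n}\psi\). The denominator in the second expression is \(Q\Z^n\)-periodic. Therefore, on each coset of \(Q\Z^n\), the function \(\psi\) is proportional to the product \(\prod_ie^{-2\lambda x_i^2}\). On a coset of \(Q\Z\) in \(\R\), the total weight \(\sum e^{-2\lambda t^2}\) is at least \(e^{-\lambda Q^2/2}\). The points with \(|t|>Q\) contribute at most \(2\sum_{j\geq1}e^{-2\lambda j^2Q^2}\leq3e^{-2\lambda Q^2}\), which is a fraction at most \(e^{-\lambda}\) of the total. Thus
\[
 p\geq(1-e^{-\lambda})^n\geq\exp(-2ne^{-\lambda})\geq e^{-\theta n/10}.
\]

Let \(Y\) have the log-concave density \(\psi\,\mathbf1_{[-Q,Q]^n}/(p\det\Lambda)\), and put \(H=-\E\log\psi(Y)\geq0\). The differential entropy of \(Y\) is \(H+\log(p\det\Lambda)\). Nonnegativity of the relative entropy with respect to the density proportional to \(e^{-\lambda G_\Lambda}\) gives
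\begin{align*}
 H+\log(p\det\Lambda)&\leq\lambda\,\E G_\Lambda(Y)+\log\bigl(Z_\Lambda(\lambda)\det\Lambda\bigr)\\
 &\leq\frac H2+\log\bigl(Z_\Lambda(\lambda)\det\Lambda\bigr).
\end{align*}
This proves the bound for \(H\).

Let \(\Omega=\{x\in[-Q,Q]^n:|H+\log\psi(x)|\leq2\sqrt n\}\). By \eqref{eq:varentropy} and Chebyshev's inequality, \(\int_\Omega\psi\geq\frac34p\det\Lambda\). Since \(\psi\leq e^{-H+2\sqrt n}\) on \(\Omega\) and \(\sqrt n\leq\theta n/100\), we obtain \eqref{eq:typical-volume}. Each vector counted in \eqref{eq:competitors} contributes at least \(e^{-2\lambda g}=e^{-\theta n/2}\) to the sum defining \(1/\psi(x)\). On \(\Omega\), this sum is at most \(e^{H+2\sqrt n}\). This proves \eqref{eq:competitors}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
Choose \(q\) by Bertrand's postulate, and take \(g,H,\Omega\) from Lemma~\ref{lem:typical}. Let \(m\) be the least integer with \(m\log q\geq H+0.62\theta n\). By \eqref{eq:refine-hyp}, \(q\leq\lambda\leq\sqrt n\leq\theta n/100\). Hence
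\begin{equation}\label{eq:m}
 m\log q\leq H+0.63\theta n\leq2\log Z_\Lambda(\lambda)+\theta n\leq\frac{3n}\lambda.
\end{equation}
It follows that \(n/m\geq\lambda\), and so \(q\leq(n/m)^\gamma\). Also \(m\geq62\sqrt n/\log n\geq n^{1/3}\). Thus Proposition~\ref{prop:hash} provides a random sparse code \(\CC\) of codimension \(m\). For \(\lambda_0\) large,
\[
 \log(8n)+me^{-(n/m)^\gamma}\leq3\sqrt n+ne^{-\lambda^\gamma}\leq\theta n/10.
\]
Therefore each tame vector lies in \(\CC\) with probability at most
\(\frac12e^{\theta n/10}q^{-m}\leq\frac12e^{-H-0.52\theta n}\).

Fix \(x\in\Omega\). By \eqref{eq:competitors}, with probability at least \(1/2\) no vector counted there has a tame residue belonging to \(\CC\). In that event, every \(r\in\Lambda'\) either satisfies \(|r|^2-2x\cdot r\geq g\) or has a residue that is not tame. Lemma~\ref{lem:safe} then shows that \(x\in V_{\Lambda'}(g)\). By Fubini's theorem, some outcome \(\CC\) satisfies \(\vol V_{\Lambda'}(g)\geq\frac12\vol\Omega\).

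Since \([\Lambda:\Lambda']\leq q^m\), the index bound follows from \eqref{eq:m}. Combining \eqref{eq:typical-volume} with \eqref{eq:m} and \(\theta n\geq100\) gives
\[
 \frac{\vol V_{\Lambda'}(g)}{\det\Lambda'}\geq\frac38e^{-0.75\theta n}\geq e^{-\theta n}.\qedhere
\]
\end{proof}

\section{Iteration and the surface area estimate}\label{sec:iteration}
It remains to iterate Proposition~\ref{prop:refine} and to prove the two theorems. Different steps use different primes and different orderings of the coordinates. We first show that the resulting lattice still has a short basis.

\begin{lemma}[A basis for an intersection]\label{lem:basis}
Let \(\CC_\ell\subset\F_{q_\ell}^n\), \(1\leq\ell\leq N\), be sparse codes over distinct primes, and put \(Q=q_1\cdots q_N\). The lattice
\[
 \Lambda=\{r\in\Z^n:r\bmod q_\ell\in\CC_\ell\text{ for all }\ell\}
\]
equals \(B\Z^n\) for an integer matrix with \(\|B\|\leq Q\bigl(1+3(b+1)Q^2\bigr)^N\).
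\end{lemma}

\begin{proof}
Let \(U_\ell\) and \(I_\ell\) describe \(\CC_\ell\) as in \eqref{eq:sparse}. By the Chinese remainder theorem, there is an integer matrix \(W_\ell\) that is congruent to \(U_\ell\) modulo \(q_\ell\) and to \(\Id\) modulo the other primes. We may take \(W_\ell-\Id\) to have entries in \([0,Q)\) and the same zero pattern as \(U_\ell-\Id\). Then \(\det W_\ell=1\). All row and column sums of \(W_\ell\) are at most \(1+3(b+1)Q^2\), and hence so is \(\|W_\ell\|\).

The product \(W=W_1\cdots W_N\) is unimodular and congruent to \(U_\ell\) modulo each \(q_\ell\). Put \(d_i=\prod_{\ell:\,i\in I_\ell}q_\ell\). An integer vector \(r\) belongs to \(\Lambda\) exactly when \(d_i\) divides \((W^{-1}r)_i\) for every \(i\). Thus \(B=W\diag(d_1,\dots,d_n)\) has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:voronoi}]
Choose an absolute constant \(\lambda_1\geq\max\{\lambda_0,(2q_0)^{2/\gamma},(8/\gamma)^{4/\gamma}\}\), and define
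\[
 \lambda_{\ell+1}=\exp\bigl(\tfrac12\lambda_\ell^{\gamma/2}\bigr).
\]
We take \(\lambda_1\) large enough that \(\lambda_{\ell+1}\geq\lambda_\ell^2\geq16\lambda_\ell\) for all \(\ell\). If \(n<(100\lambda_1)^2\), the choice \(B=\Id\) satisfies \eqref{eq:voronoi}. Assume from now on that \(n\geq(100\lambda_1)^2\).

Let \(N\geq1\) be the first index with \(\lambda_{N+1}^{-2}\leq100/\sqrt n\). Put
\[
 \theta_\ell=\lambda_{\ell+1}^{-2}\quad(1\leq\ell<N),\qquad
 \theta_N=\frac{100}{\sqrt n},\qquad g_\ell=\frac{\theta_\ell n}{4\lambda_\ell}.
\]
The sequences \(\theta_\ell\) and \(g_\ell\) are decreasing. Each pair \((\lambda_\ell,\theta_\ell)\) satisfies the last condition in \eqref{eq:refine-hyp}. In particular, \(\lambda_N\leq n\). The numbers \(u_\ell=\lambda_\ell^{\gamma/4}\) satisfy \(u_1>1\) and \(u_{\ell+1}=\exp(\gamma u_\ell^2/8)\geq e^{u_\ell}\). Since \(u_N\leq n\), we obtain
\begin{equation}\label{eq:levels}
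 N\leq\log^*n.
\end{equation}

Start with \(\Lambda_0=\Z^n\) and \(Q_0=1\). For \(\ell=1,\dots,N\), apply Proposition~\ref{prop:refine} to \(\Lambda_{\ell-1}\), with parameters \(Q_{\ell-1},\lambda_\ell,\theta_\ell\). This gives a prime \(q_\ell\), a sparse code, and a lattice \(\Lambda_\ell\supset Q_\ell\Z^n\), where \(Q_\ell=q_\ell Q_{\ell-1}\), such that
\begin{equation}\label{eq:level-core}
 \vol V_{\Lambda_\ell}(g_\ell)\geq e^{-\theta_\ell n}\det\Lambda_\ell.
\end{equation}
We check the first two conditions in \eqref{eq:refine-hyp}. At the first step, they follow from the choice of \(\lambda_1\) and from \eqref{eq:Zcube}. If step \(\ell<N\) has been performed, then
\begin{equation}\label{eq:Qgrowth}
 2q_0Q_\ell\leq(2q_0Q_{\ell-1})^2\leq\lambda_\ell^\gamma\leq\lambda_{\ell+1}^{\gamma/2}.
\end{equation}
Moreover, \eqref{eq:level-core} and Proposition~\ref{prop:outward}, with \(s=4\lambda_\ell\), give
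\[
 Z_{\Lambda_\ell}(\lambda_{\ell+1})\leq Z_{\Lambda_\ell}(16\lambda_\ell)
 \leq e^{5\theta_\ell n}\leq e^{n/\lambda_{\ell+1}}.
\]
Thus step \(\ell+1\) can be performed, and \eqref{eq:refine} yields \([\Lambda_\ell:\Lambda_{\ell+1}]\leq e^{11\theta_\ell n}\).

Put \(\Lambda=\Lambda_N\), and let \(\RR\) and \(c_r\) refer to this lattice. For \(1\leq\ell\leq N\), we have \(\sum_{j=\ell}^{N-1}\theta_j\leq2\theta_\ell\), so \([\Lambda_\ell:\Lambda]\leq e^{22\theta_\ell n}\). Passing to a sublattice removes constraints from \eqref{eq:core}. Hence \(V_\Lambda(g_\ell)\supset V_{\Lambda_\ell}(g_\ell)\), and Proposition~\ref{prop:bond} gives
\begin{equation}\label{eq:all-scales}
 \sum_{r\in\RR}c_r\min\{g_\ell,|r|^2/2\}\leq46\,\theta_\ell n,
 \qquad1\leq\ell\leq N.
\end{equation}

Set \(g_0=\infty\) and \(g_{N+1}=0\), and divide the bonds into the classes
\[
 \RR_\ell=\{r\in\RR:g_{\ell+1}<|r|^2/2\leq g_\ell\},\qquad0\leq\ell\leq N.
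\]
Using \eqref{eq:all-scales} at the scales \(\ell+1\) and \(\ell\), respectively, we find
\[
 \sum_{r\in\RR_\ell}c_r\leq184\lambda_{\ell+1}\quad(0\leq\ell<N),
 \qquad
 \sum_{r\in\RR_\ell}c_r|r|^2\leq92\,\theta_\ell n\quad(1\leq\ell\leq N).
\]
For \(\RR_0\), the sum rule \eqref{eq:bond} bounds the second sum by \(2n\). Apply Cauchy--Schwarz in the classes \(\ell<N\), and use \(|r|\leq|r|^2\) in the last class. This gives
\[
 \sum_{r\in\RR}c_r|r|
 \leq\sqrt{368\lambda_1n}+131\sqrt n\sum_{\ell=1}^{N-1}\lambda_{\ell+1}^{-1/2}+9200\sqrt n
 \leq C\sqrt n.
\]
By \eqref{eq:bond}, this is the first estimate in \eqref{eq:voronoi}.

The primes are distinct because \(q_\ell>Q_{\ell-1}\). The first inequality in \eqref{eq:Qgrowth} holds for every \(\ell\leq N\), so \(Q_N\leq(2q_0)^{2^N}\). Lemma~\ref{lem:basis} provides a basis with \(\log\|B\|\leq CN2^N\leq C'3^N\). Together with \eqref{eq:levels}, this proves the second estimate.
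\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(B\) and \(\Lambda\) from Theorem~\ref{thm:voronoi}, and put \(K=B^{-1}V_\Lambda\). The Voronoi tiling is face to face, and \(B^{-1}\Lambda=\Z^n\). Hence \(K\) is a centrally symmetric integer parallelotope that tiles face to face.

We compare areas as in \cite[Section 2]{NaorRegev}. If \(D\) is the Euclidean unit ball, then \(K+tD\subset B^{-1}(V_\Lambda+t\|B\|D)\) for \(t>0\), with equality at \(t=0\). Differentiating the volumes at \(t=0\) gives
\[
 \area(K)\leq\|B\|\,\frac{\area(V_\Lambda)}{\vol(V_\Lambda)},
\]
and \eqref{eq:main} follows from \eqref{eq:voronoi}. Finally, for fixed \(k\) and large \(n\), we have \(3^{\log^*n}\leq\log^{(k+2)}n\). The factor in \eqref{eq:main} is then at most \((\log^{(k+1)}n)^C=o(\log^{(k)}n)\).
\end{proof}

\appendix
\section{Auxiliary lemmas for the codes}\label{app:aux}
For completeness, we prove the two standard facts used in Section~\ref{sec:codes}.

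\begin{lemma}[A lossless expander]\label{lem:expander}
Let \(b=5000\), let \(q\) be a sufficiently large prime, and let \(k=\lfloor m/(1000q)\rfloor\). There is a multigraph \(\Gamma\), with the vertex sets, labels and degrees stated in Section~\ref{sec:codes}, that satisfies \eqref{eq:lonely}.
\end{lemma}

\begin{proof}
For each \(j\in\{0,\dots,b\}\) and each of the \(2q\) labels, choose an independent uniformly random permutation of \([m]\). Join \((j,i)\) to the image of \(i\) by an edge with that label. The degrees are as required.

Fix a set \(X\) of \(s\) left vertices, where \(1\leq s\leq k\), and reveal its \(2qs\) edges one at a time. Each edge repeats an earlier right endpoint with conditional probability at most \(2qs/(m-s)\leq4qs/m\). The number of edges that are not lonely is at most twice the number of repetitions. Put \(J=\lceil qs/20\rceil\) and \(u=160eqs/m\), so that \(u<1/2\). The probability that \(X\) violates \eqref{eq:lonely} is at most
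\[
 \binom{2qs}J\Bigl(\frac{4qs}m\Bigr)^J\leq u^J\leq u^{qs/20}.
\]
There are at most \((e(b+1)m/s)^s=(160e^2(b+1)q/u)^s\) such sets. The total probability of failure is therefore at most
\[
 \sum_{s\geq1}\bigl(160e^2(b+1)q\,2^{1-q/20}\bigr)^s,
\]
which is less than one for large \(q\).
\end{proof}

\begin{lemma}[A diagonal correction]\label{lem:diagonal}
For every square matrix \(M\) over a field, there is a diagonal matrix \(E\) with entries in \(\{0,1\}\) such that \(M+E\) is invertible.
\end{lemma}

\begin{proof}
Choose the diagonal entries in order, keeping the leading principal minors nonzero. The \(i\)th minor is an affine function of \(E_{ii}\) whose slope is the preceding minor, or \(1\) if \(i=1\). It cannot vanish at both \(0\) and \(1\).
\end{proof}

\end{document}
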